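\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\q{\frac12}
\def\les{\lesssim}
\def\Av{\operatorname{Av}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{t1}{Theorem}
\newtheorem{l1}{Lemma}
\newtheorem{p1}{Proposition}

\begin{document}
\title{On Rough Schr\"odinger Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Schr\"odinger maps from the line to the sphere are globally well-posed for large data in the critical space $H^{1/2}$, and ill-posed below it. The flow still extends continuously to all $L^2$ data whose primitive does not retrace itself, and the same holds for radial maps on the plane. We also construct the flow for Brownian data on the line and prove that it preserves the Gibbs measure.
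\end{abstract}

\maketitle

\section{Introduction}

The energy of a map $u:\R^n\to\S^2\subset\R^3$ is $E(u)=\q\int|\nabla u|^2dx$. The area form of the sphere makes the space of such maps symplectic, and the Hamiltonian flow of $E$ is the Schr\"odinger map equation
\beq\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\eeq
We fix $Q=(0,0,1)$ and write $H^s_Q$ for the set of $\S^2$-valued maps with $u-Q\in H^s$, with the $H^s$ distance. We put $L^2_Q=H^0_Q$.

Scaling singles out the exponent $s=\frac n2$. Bejenaru \cite{Be} solved \eqref{SM} locally in time for small data in $H^{\frac n2+\e}$, $n\ge2$, and set out three goals for the subject:
\begin{itemize}
\item a local theory above the critical exponent;
\item a global theory for small data at the critical exponent;
\item an answer to whether large data blow up at that exponent.
\end{itemize}
For $n\ge2$ the second goal was reached by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. For $n=2$ large solutions can blow up \cite{MRR,Pe}, while radial $H^2$ solutions are global \cite{GK}.

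For $n=1$ the critical problem has, to our knowledge, remained open even for small data. In this dimension \eqref{SM} has two further meanings, and both call for data rougher than $H^{\q}$. First, $u$ is the tangent of a curve $\gamma$ which moves by the binormal flow $\gamma_t=\gamma_x\times\gamma_{xx}$. A curve with a corner has $u\notin H^{\q}_{loc}$, and a general rectifiable curve has $u$ merely measurable. Second, \eqref{SM} is the continuum Heisenberg ferromagnet. Its Gibbs measure $e^{-E(u)}du$ is the law of Brownian motion on $\S^2$, whose paths also lie outside $H^{\q}_{loc}$. Constructing the dynamics for this measure and proving its invariance is a well-known open problem, see \cite{AKV}.

Here is what is known on the line. Smooth solutions are global \cite{CSU,RRS}. The Hasimoto transform turns \eqref{SM} into the focusing cubic NLS at the cost of one derivative, which gives solutions in $H^1$ \cite{CSU,NSVZ}. Harrop-Griffiths, Killip and Visan \cite{HKV} proved that this NLS is well-posed in the range corresponding to $s>\q$, but it is ill-posed at the endpoint. Banica and Vega \cite{BV} constructed the evolution of a class of polygonal lines. For closed curves, Jerrard and Smets \cite{JS1,JS2} obtained weak solutions and weak-strong uniqueness, and found a discontinuity in the weak $H^{\q}$ topology. Invariance of the Gibbs measure is known for the integrable spin chain, by Angelopoulos, Killip and Visan \cite{AKV}. The closest result for a PDE is the invariance of white noise for KdV \cite{KMV}.

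We treat the critical, the rectifiable and the Brownian problems by one method. For a smooth solution let $T(t,x;\l)$ be the $2\times2$ matrix which propagates the Lax pair from time $0$ to time $t$. It has two properties.
\begin{itemize}
\item ({\it analyticity}) $T$ is entire in $\l$ and unitary for real $\l$. Its derivative at $\l=0$ is the displacement $\gamma(t,x)-\gamma(0,x)$.
\item ({\it factorization}) In the upper half-plane $T=\Phi(t)e^{2i\l^2t\sigma_3}\Phi(0)^{-1}$, where $\Phi$ is bounded and $a=\det\Phi$ is conserved.
\end{itemize}
The matrix $\Phi$ involves no derivative of $u$. Suppose that $T$ and $\tilde T$ arise as limits from two approximations of the same datum. In $\tilde TT^{-1}$ both $\Phi(0)$ and the exponential cancel, and what remains is bounded by $2/|a|$. Unless $a$ decays exponentially, Bernstein's inequality forces the two displacements to agree.

Exponential decay of $a$ turns out to have a geometric meaning. Let $\gamma(x)=\int_0^xu$. Following Hambly and Lyons \cite{HL}, an arc $\gamma|_{[x_0,x_1]}$, $x_0<x_1$, is {\it tree-like} if there is a continuous $h\ge0$ with $h(x_0)=h(x_1)=0$ and
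\beq\label{tree}
|\gamma(y)-\gamma(x)|\le h(x)+h(y)-2\min_{[x,y]}h
\eeq
for $x_0\le x\le y\le x_1$. Such an arc goes out and returns along its own track. We call $u$ {\it reduced} if $\gamma$ has no tree-like arc. Near a maximum of $h$ a tree-like arc contains arbitrarily short closed subarcs, so $u$ is reduced whenever $\gamma$ is locally injective.

\begin{t1}\label{T1}
Let $n=1$.

a) For $\q\le s\le1$ the map $(t,u_0)\mapsto u(t)$ extends uniquely from smooth data to a continuous flow $\R\times H^s_Q\to H^s_Q$. Every orbit is bounded in $H^s_Q$ and solves $u_t=(u\times u_x)_x$ in the sense of distributions.

b) There are smooth data $u^k_0$, convergent in $H^s_Q$ for every $0\le s<\q$, such that for no $t>0$ does $u^k(t)$ have a subsequence convergent in $L^2_Q$.
\end{t1}

\begin{t1}\label{T2}
Let $n=1$. The set $\mathcal R$ of reduced maps in $L^2_Q$ is a dense $G_\delta$ which contains $H^{\q}_Q$. The smooth flow extends uniquely to a flow $\R\times\mathcal R\to\mathcal R$ which is continuous for the $L^2$ distance. It conserves $\|u-Q\|_{L^2}$, and the displacement $\Gamma(t,x)=\int_0^tu\times u_x\,dt'$ extends continuously as well.
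\end{t1}

The quantity $\q\|u-Q\|_{L^2}^2=\int(1-u_3)dx$ is the excess of the length of $\gamma$ over its height. Thus $\gamma(0,x)+\Gamma(t,x)$ is a canonical binormal flow for every simple, locally rectifiable curve of finite excess length.

For the Brownian problem, let $\mu$ be the law on $C(\R;\S^2)$ of the two-sided stationary Brownian motion with generator $\q\Delta_{\S^2}$. Other temperatures follow by scaling. The integrable spin chain with mesh $1/N$ is
\beq\label{chain}
\dot s_j=N^2(A_{j+1}-A_j),\qquad A_j=\frac{2\,s_{j-1}\times s_j}{1+s_{j-1}\cdot s_j},\qquad s_j\in\S^2,\ j\in\Z .
\eeq
Its Gibbs measure $\mu_N$ is the law of the stationary Markov chain with transition density proportional to $(1+s_j\cdot s_{j+1})^{2N}$. A {\it Gibbs solution} is a random global solution of \eqref{chain} which has law $\mu_N$ at every time. We identify it with the piecewise linear function $u^N$ given by $u^N(t,j/N)=s_j(t)$.

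By \cite{AKV}, $\mu_N$-almost every datum has a global solution, and these form a Gibbs solution. By the invariance principle $\mu_N\to\mu$ weakly, so the data can be coupled to converge almost surely. Spaces of continuous functions carry the locally uniform topology.

\begin{t1}\label{T3}
There is a Borel map $u_0\mapsto u$ from $C(\R;\S^2)$ to $C(\R^2;\S^2)$, unique up to a $\mu$-null set, with the following properties.

a) If $u^N$ are Gibbs solutions on a common probability space and $u^N(0)\to u_0$ in probability, then $u^N\to u$ in probability.

b) The maps $S_t:u_0\mapsto u(t)$ preserve $\mu$. For all $t,t'$ we have $S_0=\mathrm{id}$ and $S_tS_{t'}=S_{t+t'}$ almost everywhere.

c) For $t\in\R$ and $\chi\in C_c^\infty(\R)$, almost surely
\beq\label{ito}
\int\chi\,(u(t)-u_0)\,dx=-\int_0^t\Big(\int\chi'(x)\,u(t',x)\times d_xu(t',x)\Big)dt',
\eeq
where the inner integral is an It\^o integral in $x$.
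\end{t1}

Finally, the method applies to radial maps on the plane, one full derivative below scaling. We regard them as functions of $y=|x|^2/4\in[0,\infty)$, and use this variable in the definition of a reduced map.

\begin{t1}\label{T4}
Let $n=2$. The flow of radial $H^2_Q$ solutions extends uniquely to a continuous flow on the set of reduced radial maps in $L^2_Q$, with the $L^2$ distance.
\end{t1}

These results have limits. Uniqueness means uniqueness of the limit of the approximate solutions; we do not claim it among all weak solutions. We do not treat the circle. The proofs use integrability and say nothing about nonradial maps for $n\ge2$.

Several ingredients are borrowed. The continuous and discrete Lax pairs are in \cite{FT}, and the integrability of the radial problem goes back to \cite{MY}. The curve is recovered from $T$ by Sym's formula \cite{Sy}. Dividing two solutions of a Riemann--Hilbert problem is classical, and integrable flows are viewed as entire matrices acting on Weyl solutions in \cite{Re}. The use of $a(i\kappa)$ to control Sobolev norms follows \cite{KT,KVZ}. The growth of transfer matrices was related to the length of a curve in \cite{HL,BG}. The white noise spectral problem is known to be explicitly solvable \cite{KM}, and antipodal jumps are known to spread anomalously \cite{GMI}. The irreducibility condition in Section \ref{rad} is modeled on \cite{Ts}.

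Section \ref{not} fixes notation and contains the Bernstein inequality. Section \ref{lin} studies the spectral problem at a fixed time. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{det}, Theorem \ref{T3} in Section \ref{gib} and Theorem \ref{T4} in Section \ref{rad}.

\section{Notations and Definitions}\label{not}

Constants in $\les$ are absolute unless a dependence is indicated. We always write $\l=\xi+i\eta$ and $\C_+=\{\eta>0\}$. Vectors carry the Euclidean norm and matrices the operator norm. The standard basis of $\C^2$ is $e_1,e_2$.

For $v\in\R^3$ let $[v]=\sum v_j\sigma_j$, with $\sigma_j$ the Pauli matrices, so that
$$[v][w]=v\cdot w+i[v\times w].$$
The {\it direction} of $\psi\in\C^2\setminus0$ is the point $\nu\in\S^2$ such that $\langle[v]\psi,\psi\rangle=|\psi|^2\,v\cdot\nu$ for all $v$. Unit vectors $\psi,\psi'$ with directions $\nu,\nu'$ satisfy
\beq\label{dir}
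2|\langle\psi,\psi'\rangle|^2=1+\nu\cdot\nu',\qquad 2|\det(\psi,\psi')|=|\nu-\nu'| .
\eeq
Let $\psi^\flat$ be the row $(\psi_2,-\psi_1)$. The adjugate of $\Phi=(\psi,\phi)$ has rows $\phi^\flat,-\psi^\flat$, and $|\Phi^{-1}|=|\Phi|/|\det\Phi|$.

By a smooth solution on the line we mean the unique global solution $u\in C(\R;H^\infty_Q)$ with $u_0\in H^\infty_Q$, see \cite{CSU,RRS}. It conserves $\|u-Q\|_{L^2}$ and $E$. Smooth data are dense in $H^s_Q$ for $0\le s\le 1$. For $s\ge\q$ one mollifies and projects onto the sphere, and for $s<\q$ one smooths step functions. Equation \eqref{SM} is the compatibility condition for
\begin{align}
\Psi_x&=i\l[u]\Psi,\label{Lx}\\
\Psi_t&=V\Psi,\qquad V=i\l[u\times u_x]+2i\l^2[u].\label{Lt}
\end{align}
If $\Psi\ne0$ solves \eqref{Lx} and has direction $\nu$, differentiating $\Psi\Psi^*$ gives
\beq\label{nu}
(\log|\Psi|)_x=-\eta\,u\cdot\nu,\qquad \nu_x=-2\xi\,u\times\nu-2\eta\,(u-(u\cdot\nu)\nu).
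\eeq
We write $M(y,x;\l)$ for the transfer matrix of \eqref{Lx} from $x$ to $y$. It satisfies $|M|\le e^{|\eta||y-x|}$ and $\partial_\l M|_{\l=0}=i[\gamma(y)-\gamma(x)]$.

For a function $g$ on $\C_+$ put
$$\Av_r g=\frac2{\pi r}\int_0^\pi g(re^{i\theta})\sin\theta\,d\theta,$$
so that $\Av_r\eta=1$. Let $f\not\equiv0$ be holomorphic in $\C_+$, scalar or vector valued, with $|f|\le Ce^{C\eta}$. Its {\it type} is
$$\tau(f)=\limsup_{\kappa\to\infty}\kappa^{-1}\log|f(i\kappa)|.$$
We use the following consequences of the Nevanlinna factorization \cite[Theorems 9 and 10]{dB}. The type is finite, and
\begin{gather}
r^{-1}\log|f(re^{i\theta})|\to\tau(f)\sin\theta\quad\mbox{in }L^1(\sin\theta\,d\theta)\mbox{ as }r\to\infty,\label{ty1}\\
|f|\le1\ \Longrightarrow\ |f|\le e^{\tau(f)\eta}.\label{ty2}
\end{gather}
The vector case follows from the scalar one by taking components. In particular $\Av_r\log|f|\to\tau(f)$, and types add under multiplication by scalar functions.

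A holomorphic $SL_2(\C)$-valued function $R$ on a disc centered at $0$ is {\it admissible} if $R(0)=I$ and $R$ is unitary for real $\l$. Admissible functions form a group, on which $R\mapsto R'(0)$ is additive. They satisfy $R(\bar\l)^*=R(\l)^{-1}$, hence $|R(\bar\l)|=|R(\l)|$.

\begin{l1}\label{bern}
If $R$ is admissible near $\{|\l|\le r\}$, then $|R'(0)|\le\Av_r\log|R|$.
\end{l1}

\begin{proof}
The function $\log|R|$ is continuous, subharmonic, and zero on the real axis. In the upper half-disc it lies below the harmonic function with the same boundary values. By a sine expansion, the latter equals $\kappa\Av_r\log|R|+O(\kappa^2)$ at $i\kappa$. On the other hand $R'(0)=i[v]$ with $v\in\R^3$, so $\log|R(i\kappa)|=\kappa|v|+O(\kappa^2)$. Let $\kappa\to0$.
\end{proof}

\section{Linear estimates}\label{lin}

In this section $u\in L^2_Q(\R)$, and $P=\q(1-[u])$ is the associated orthogonal projection. We construct $\Phi$ and $a$, and show that $a$ detects both the regularity of $u$ and the tree-like arcs of $\gamma$.

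\begin{l1}\label{jost}
For $\l\in\C_+$ the problems
$$\psi_x=-2i\l P\psi,\quad\psi(+\infty)=e_1;\qquad \phi_x=2i\l(1-P)\phi,\quad\phi(-\infty)=e_2$$
have unique solutions. They are holomorphic in $\l$, and $|\psi|,|\phi|\le1$. For two maps $u,\tilde u$,
\beq\label{lip}
|\psi(x)-\tilde\psi(x)|+\eta^{\q}\|P\psi-\tilde P\tilde\psi\|_{L^2(x,\infty)}\les|\l|\eta^{-\q}\|u-\tilde u\|_{L^2(x,\infty)} .
\eeq
The same bound holds for $|\phi(x)-\tilde\phi(x)|$, with the interval $(-\infty,x)$.
\end{l1}

\begin{proof}
By symmetry we consider only $\psi$. Every solution satisfies $(|\psi|^2)_x=4\eta|P\psi|^2$. This gives uniqueness, and
\beq\label{en}
|\psi(x)|^2+4\eta\|P\psi\|^2_{L^2(x,\infty)}=1 .
\eeq
Suppose first that $u=\tilde u=Q$ near $+\infty$, so that existence is clear. Put $\delta=\psi-\tilde\psi$ and $D=P-\tilde P$. Since $D=PD+D\tilde P$,
$$\delta_x=-2i\l\,(P\delta+PD\tilde\psi+D\tilde P\tilde\psi),$$
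and therefore
$$(|\delta|^2)_x\ge2\eta|P\delta|^2-2|\l|^2\eta^{-1}|D|^2-4|\l||D||\tilde P\tilde\psi||\delta| .$$
Let $m=\sup_{[x,\infty)}|\delta|$ and $b=|\l|\eta^{-\q}\|D\|_{L^2(x,\infty)}$. Integrating and using \eqref{en}, we bound both $m^2$ and $2\eta\|P\delta\|^2_{L^2(x,\infty)}$ by $2b^2+2bm$. This proves \eqref{lip}.

For general $u$ we replace $u$ by $Q$ far out and pass to the limit by \eqref{lip}. The boundary condition follows from \eqref{lip} with $\tilde u=Q$.
\end{proof}

The functions $e^{i\l x}\psi$ and $e^{-i\l x}\phi$ solve \eqref{Lx}. We define
$$\Phi=(\psi,\phi),\qquad a(\l)=\det\Phi .$$
Then $a$ is independent of $x$, $|a|\le1$ and $|\Phi|\le\sqrt2$. By \eqref{lip}, $\Phi$ depends continuously on $u\in L^2_Q$, uniformly in $x$. Also $a(i\kappa)\to1$ as $\kappa\to0$, so $a\not\equiv0$. Finally
\beq\label{ends}
\Phi(+\infty)=\operatorname{diag}(1,a),\qquad\Phi(-\infty)=\operatorname{diag}(a,1).
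\eeq
This is explicit when $u-Q$ has compact support, and follows in general by approximation.

For $\kappa>0$ we measure the regularity of $u$ by
$$\beta(u,\kappa)=\int\frac{\kappa\zeta^2}{4\kappa^2+\zeta^2}\,|\widehat{u-Q}(\zeta)|^2d\zeta,$$
with the unitary Fourier transform.

\begin{l1}\label{besov}
We always have $\beta(u,\kappa)\le-8\log|a(i\kappa)|$. If $\beta(u,\kappa)<\frac14$, then also $-\log|a(i\kappa)|\le2\beta(u,\kappa)$.
\end{l1}

\begin{proof}
By continuity we may assume that $u-Q$ has compact support. Let $\nu$ be the direction of $\psi$ at $\l=i\kappa$, and $I(x)=\kappa\int_x^\infty|u-\nu|^2$. By \eqref{nu},
\beq\label{bike}
I(x)=-2\log|\psi(x)|,\qquad \nu_x=2\kappa(\nu-u)-\kappa|u-\nu|^2\nu,
\eeq
and $|\nu_x|\le2\kappa\min(1,|u-\nu|)$. By \eqref{ends}, $I(-\infty)=-2\log|a(i\kappa)|$. If this is finite, we split $u=(u-\nu)+\nu$ to get
$$\beta^{\q}\le\kappa^{\q}\big(\|u-\nu\|_{L^2}+(2\kappa)^{-1}\|\nu_x\|_{L^2}\big)\le2I(-\infty)^{\q}.$$
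This is the first claim.

Let $v(x)=2\kappa\int_x^\infty e^{-2\kappa(y-x)}u(y)dy$. Then $v_x=2\kappa(v-u)$ and $\beta=\kappa\|u-v\|_{L^2}^2$. By \eqref{bike},
$$(\nu-v)(x)=\kappa\int_x^\infty e^{-2\kappa(y-x)}|u-\nu|^2\nu\,dy .$$
Young's inequality gives $I(x)^{\q}\le\beta^{\q}+\q I(x)$. If $\beta<\frac14$, this excludes $I(x)=1$. As $I$ is continuous and $I(+\infty)=0$, we get $I<1$ and then $I\le4\beta$.
\end{proof}

\begin{p1}\label{red}
The map $u$ is reduced if and only if $\tau(a)=0$. Its restriction to $[0,\infty)$ is reduced if and only if $\tau(\psi(0))=0$.
\end{p1}

\begin{proof}
By \cite[Theorem 4]{HL}, all iterated integrals of a tree-like path of bounded variation vanish. If $\gamma|_{[x_0,x_1]}$ is tree-like, the Picard series thus gives $M(x_1,x_0)\equiv I$. Hence $|a|\le|\psi(x)|\le e^{-\eta(x_1-x_0)}$ for $x\le x_0$. This proves one direction of both statements.

For the converse put
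$$\Psi=e^{i\l x}\psi,\qquad \ell=\log|\Psi|,\qquad h(x)=\tau(\Psi(x))=-x+\tau(\psi(x)).$$
Since $|\ell_x|\le\eta$, the function $h$ is Lipschitz. By \eqref{ty2},
\beq\label{tail}
0\ge\tau(\psi(x))\ge\log|\psi(x;i)|\to0\quad\mbox{as }x\to+\infty .
\eeq

{\bf Step 1: $h$ satisfies \eqref{tree} for all $x<y$.} Let $K(x)\in SU(2)$ have first column $\Psi/|\Psi|$. In the frame $K$, the system \eqref{Lx} has the traceless matrix $W=i\l K^{-1}[u]K-K^{-1}K_x$. Since $e^\ell e_1$ is a solution, $W$ is upper triangular with diagonal $(\ell_x,-\ell_x)$. Its Hermitian part has norm $\eta$, so $|W_{12}|\le2\eta$. Solving the triangular system gives
$$|M(y,x)|\le e^{|\ell(y)-\ell(x)|}+2\eta\int_x^ye^{\ell(x)+\ell(y)-2\ell(p)}dp,$$
and so
$$\log|M(y,x)|\le\log(1+2\eta(y-x))+\ell(x)+\ell(y)-2\min_{[x,y]}\ell .$$
Replacing $[x,y]$ by a finite grid changes the minimum by at most $\eta$ times the mesh. Hence \eqref{ty1} gives $\Av_r\min\ell\to\min h$. Lemma \ref{bern} with $r\to\infty$ now yields \eqref{tree}.

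{\bf Step 2: if $u$ is reduced then $\tau(\psi(x))=0$.} Suppose $h(x)\le h(y)$ for some $x<y$. The minimum $c$ of $h$ on $[x,y]$ is attained at some $x_0<y$. Since $h(+\infty)=-\infty$, there is a first $x_1\ge y$ with $h(x_1)=c$. Then $h-c$ shows that $\gamma|_{[x_0,x_1]}$ is tree-like, a contradiction.

So $h$ is decreasing, and \eqref{tree} reads $|\gamma(y)-\gamma(x)|\le h(x)-h(y)$. Summing over partitions and using $|\gamma_x|=1$, we get $y-x\le h(x)-h(y)$. This says that $\tau(\psi(x))\ge\tau(\psi(y))$, and \eqref{tail} concludes the step. Only arcs to the right of $x$ were used, so the half-line statement is proved.

{\bf Step 3.} In the same way $\tau(\phi(x))=0$. From $M(1,0)\Phi(0)=\Phi(1)e^{i\l\sigma_3}$ we obtain
$$aM(1,0)=e^{i\l}\psi(1)\phi(0)^\flat-e^{-i\l}\phi(1)\psi(0)^\flat .$$
Thus $|\phi(1)||\psi(0)|\le|a|+e^{-2\eta}\le2e^{\max(\tau(a),-2)\eta}$. Apply $\Av_r\log$ and let $r\to\infty$ to get $\tau(a)=0$.
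\end{proof}

\section{Estimates in $L^2$ and $H^s$}\label{det}

The main result of this section is the convergence of the displacements.

\begin{p1}\label{conv}
Let $u^k$ be smooth solutions with $u^k_0\to u_0\in\mathcal R$ in $L^2_Q$. Let $t_k\to t\in\R$ and $x_k\to x\in[-\infty,\infty]$. Then $\Gamma^k(t_k,x_k)$ converges to a limit which depends only on $(u_0,t,x)$. The limit is zero if $x=\pm\infty$.
\end{p1}

\begin{proof}
For a smooth solution define $T$ by $T_t=VT$, $T(0,x;\l)=I$. It is entire and admissible, and $T'(0)=i[\Gamma]$. It carries solutions of \eqref{Lx} at time $0$ to solutions at time $t$, and it tends to $e^{2i\l^2t\sigma_3}$ as $x\to\pm\infty$. The uniqueness in Lemma \ref{jost} gives
\beq\label{fac}
T(t,x)\Phi(0,x)=\Phi(t,x)e^{2i\l^2t\sigma_3},\qquad\l\in\C_+ .
\eeq
In particular $a$ is conserved.

{\bf Compactness.} By \eqref{fac}, the matrices $T^k=T^k(t_k,x_k)$ satisfy
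$$0\le\log|T^k|\le\log2+2|t_k||\l|^2-\log|a^k|\quad\mbox{in }\C_+ .$$
Fix $r$ and choose $\kappa>2r$ with $a(i\kappa)\ne0$, where $a$ belongs to $u_0$. The function $-\log|a^k|$ is nonnegative and superharmonic. For $0<\eta<r$, the Poisson inequality in the half-plane above height $\eta$ gives
$$\int_{-r}^r-\log|a^k(\xi+i\eta)|\,d\xi\les-\kappa\log|a^k(i\kappa)| .$$
The right side is bounded for large $k$. By the symmetry $\l\mapsto\bar\l$, the subharmonic functions $\log|T^k|$ are bounded in $L^1$ on every disc. Hence $T^k$ is locally bounded, and is a normal family.

{\bf Uniqueness.} Let $\Phi_0$ be the matrix $\Phi$ of $u_0$ at $x$, given by \eqref{ends} if $x=\pm\infty$. By Lemma \ref{jost}, $\Phi^k(0,x_k)\to\Phi_0$. So every limit $T$ of the family is entire, admissible, and satisfies
\beq\label{RH}
|T\Phi_0e^{-2i\l^2t\sigma_3}|\le\sqrt2\quad\mbox{in }\C_+ .
\eeq
The matrix in \eqref{RH} has determinant $a$. If $\tilde T$ is another entire admissible function satisfying \eqref{RH}, then $|\tilde TT^{-1}|\le2/|a|$. By Lemma \ref{bern} and Proposition \ref{red},
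$$|\tilde T'(0)-T'(0)|\le\lim_{r\to\infty}\Av_r\log(2/|a|)=-\tau(a)=0 .$$
This proves the convergence. For $x=\pm\infty$ the matrix $\Phi_0$ is diagonal, and we may take $\tilde T=e^{2i\l^2t\sigma_3}$, for which $\tilde T'(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $u\in H^{\q}_Q$, then $\beta(u,\kappa)\to0$ as $\kappa\to\infty$ by dominated convergence. Lemma \ref{besov} and Proposition \ref{red} give $u\in\mathcal R$. By \eqref{ty2}, $\tau(a)=\sup_{\C_+}\eta^{-1}\log|a|$, which is lower semicontinuous in $u$. Thus $\mathcal R=\bigcap_m\{\tau(a)>-1/m\}$ is a dense $G_\delta$.

Let $u^k$ and $t_k$ be as in Proposition \ref{conv}. By Lemma \ref{besov} and the conservation of $a^k$,
$$\limsup_{k\to\infty}\int_{|\zeta|>\kappa}|\widehat{u^k(t_k)-Q}|^2d\zeta\les-\kappa^{-1}\log|a(i\kappa)| .$$
Since $\tau(a)=0$, the right side can be made arbitrarily small by the choice of $\kappa$. Next, $\Gamma_x=u(t)-u(0)$ gives
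$$\int_x^\infty|u^k(t_k)-Q|^2=\int_x^\infty|u^k_0-Q|^2+2\Gamma^k_3(t_k,x).$$
By Proposition \ref{conv} this tends to zero along any subsequence with $x=x_k\to+\infty$. The same holds at $-\infty$. Hence $u^k(t_k)$ is precompact in $L^2_Q$.

Proposition \ref{conv} determines the integral of any limit over any bounded interval. So $u^k(t_k)$ converges to a map $u(t)$ which depends only on $(u_0,t)$. It has the same $a$ and the same $\|u-Q\|_{L^2}$ as $u_0$, so it lies in $\mathcal R$. Since the approximating sequences were arbitrary, a diagonal argument shows that $u$ and $\Gamma$ are jointly continuous. The group law passes to the limit.
\end{proof}

Passing to a subsequence, we also see that \eqref{fac} holds for every solution in $\mathcal R$, with some entire $T$.

\begin{proof}[Proof of Theorem \ref{T1}]
a) Let $\q\le s<1$, and let $u_0$ range over a compact subset of $H^s_Q$. On this set $\beta(u_0,\kappa)<\frac14$ for all $\kappa$ larger than some $\kappa_0$. Lemma \ref{besov} gives
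$$\beta(u(t),\kappa)\le16\,\beta(u_0,\kappa),\qquad t\in\R,\ \kappa\ge\kappa_0 .$$
We multiply by $\kappa^{2s-2}$ and integrate over $\kappa\ge K$, where $K\ge\kappa_0$. The result is
$$\int\frac{\zeta^2\,|\widehat{u(t)-Q}|^2}{(K+|\zeta|)^{2-2s}}\,d\zeta\les_s\int\frac{\zeta^2\,|\widehat{u_0-Q}|^2}{(K+|\zeta|)^{2-2s}}\,d\zeta .$$
The right side is bounded and tends to zero as $K\to\infty$, uniformly on the compact set. So the orbits are bounded in $H^s_Q$ and have uniformly small high frequency tails. The continuity in Theorem \ref{T2} therefore holds in $H^s_Q$.

For $s=1$, lower semicontinuity gives $E(u(t))\le E(u_0)$, and the group law gives equality. Continuity follows from weak convergence and convergence of norms. Finally, $u\times u_x$ is defined as a distribution by the pairing of $H^{\q}$ with $H^{-\q}$. It is continuous on $H^{\q}_Q$, so the equation passes to the limit.

b) For large $H$ let $p=(1+e^{2H})^{-1}$ and pick $w\in\S^2$ with $w_3=2p-1$. Let $u^H_0$ equal $w$ on $[0,1]$ and $Q$ elsewhere. As $H\to\infty$ we have $w\to-Q$, so these data converge in every $H^s_Q$, $s<\q$. At $t=x=0$ we have $\phi=e_2$ and $\psi=(1-P+e^{2i\l}P)e_1$, where $P=\q(1-[w])$. Thus
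$$a=p+(1-p)e^{2i\l},\qquad|\psi_2|=\sqrt{p(1-p)}\,|e^{2i\l}-1| .$$
In particular $u^H_0\in\mathcal R$. The zeros of $a$ are $\l_m=\pi(m+\q)+iH$. We keep those with real part in $[H,2H]$. Their number lies between $H/4$ and $H$.

Fix $t>0$ and $x\le0$. At $\l_m$ we have $\phi(0,x)=C_m\psi(0,x)$ with $|C_m|=e^{H(1+2|x|)}$. By \eqref{fac}, $\phi(t,x)=C_me^{4i\l_m^2t}\psi(t,x)$ there, so
$$|\phi(t,x;\l_m)|\le e^{H(1+2|x|)-8tH^2}.$$
Let $b_m=(\l-\l_m)/(\l-\bar\l_m)$, $B=\prod b_m$ and $B_m=B/b_m$. Since $|b_l(\l_m)|\ge1/H$ for $l\ne m$, we have $|B_m(\l_m)|\ge H^{-H}$. Therefore
$$g=\sum_m\phi(t,x;\l_m)\,B_m/B_m(\l_m)$$
tends to zero uniformly on $\C_+$ as $H\to\infty$. The function $\phi(t,x)-g$ vanishes at each $\l_m$, so it is bounded by $(1+o(1))|B|$. Also $|b_m(i)|^2\le1-\frac1{2H}$. Consequently
$$\limsup_{H\to\infty}|\phi(t,x;i)|\le e^{-1/16}.$$
Lemma \ref{jost} with $\tilde u=Q$ now gives an absolute $c>0$ such that
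$$\liminf_{H\to\infty}\|u^H(t)-Q\|_{L^2(-\infty,x)}\ge c\quad\mbox{for all }t>0,\ x\le0 .$$
So no subsequence converges in $L^2_Q$.

To get smooth data, take $H=k$ and smooth the two jumps on a scale $\delta_k\to0$. The error in $H^s$ is $O(\delta_k^{1/2-s})$. By Theorem \ref{T2} we can choose $\delta_k$ so that the solution changes by at most $1/k$ in $L^2$ for $|t|\le k$.
\end{proof}

\section{Estimates involving the Gibbs measure}\label{gib}

Brownian data do not decay, and there is no function $a$. We replace \eqref{fac} by a factorization which holds for each fixed $\l$ with a random error of size $e^{o(|\l|)}$. This is enough for Lemma \ref{bern}.

Write $\e=1/N$. For a Gibbs solution put $\Gamma(t,x)=N\int_0^tA_{\lfloor Nx\rfloor}dt'$. By \eqref{chain},
\beq\label{cons}
\int_x^y(u^N(t)-u^N(0))=\Gamma(t,y)-\Gamma(t,x)+O(\e).
\eeq
The main result of this section is the following.

\begin{p1}\label{cauchy}
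Consider two sequences of Gibbs solutions on one probability space, with $N,\tilde N\to\infty$, whose data converge in probability to the same path. Then $\E|\Gamma(t,x)-\tilde\Gamma(t,x)|\to0$ for all $t,x$.
\end{p1}

\subsection{Basic estimates}

Let $s$ have law $\mu_N$ and let $\F_j=\sigma(s_i:i\ge j)$. The Markov chain is reversible and its steps are isotropic. If $\theta$ is the angle of a step, then $y=\tan^2(\theta/2)=|A_j|^2/4$ is independent of $\F_j$ and has density $(2N+1)(1+y)^{-2N-2}$. Hence
\beq\label{step}
\E(s_{j-1}|\F_j)=\tfrac N{N+1}s_j,\quad\E(A_j|\F_j)=0,\quad\E|A_j|^p\les_p\e^{p/2}\quad(p\le N).
\eeq
The analogous identities hold in the direction of increasing $j$.

The discrete Lax pair is
$$L_j=\frac{1+i\e\l[s_j]}{\sqrt{1+\e^2\l^2}},\qquad V_j=\frac{iN\l[A_j]+i\l^2[B_j]}{1+\e^2\l^2},\qquad B_j=\frac{2(s_{j-1}+s_j)}{1+s_{j-1}\cdot s_j},$$
for $|\l|<N$. We have $B_j=2s_j+s_j\times A_j$ and $B_{j+1}=2s_j-s_j\times A_{j+1}$. Using these and comparing powers of $\l$, one checks that \eqref{chain} implies $\dot L_j=V_{j+1}L_j-L_jV_j$.

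From now on $\l\in\C_+$, $|\l|=r\ge10$ and $N\ge r^4$. Define $\alpha>0$ and $X$ by
$$\tanh\alpha=\frac{2\e\eta}{1+\e^2r^2},\qquad X(c)=\cosh\alpha-c\sinh\alpha .$$
Then $\alpha=2\e\eta(1+O(\e^2r^2))$, and $L_j$ is $e^{-\alpha[s_j]/2}$ times a unitary matrix which commutes with $[s_j]$. Let $\Psi_{j+1}=L_j\Psi_j$ have directions $\nu_j$, and put $c_j=s_j\cdot\nu_j$ and $c_j'=s_j\cdot\nu_{j+1}$. Then
\beq\label{rec}
\frac{|\Psi_{j+1}|^2}{|\Psi_j|^2}=X(c_j),\qquad c_j'=\frac{c_j\cosh\alpha-\sinh\alpha}{X(c_j)} .
\eeq

\begin{l1}\label{weyl}
Almost surely there is a nonzero solution $\Psi_j$ which decays exponentially as $j\to+\infty$, unique up to a factor. Its direction $\nu_j$ is $\F_j$-measurable. Given $s_j$, it has a density $\les(1+\eta)e^{-3\eta(1-c_j)}$. For every integer $\Lambda\ge1$,
\beq\label{lln}
\E\Big|\e\sum_{0\le j<\Lambda N}\big(2\eta(1-c_j^2)-c_j\big)\Big|\les\Lambda^{\q}(1+\eta)^{-\q}+\Lambda\e r^2 .
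\eeq
\end{l1}

\begin{proof}
Consider the Markov step $(s_{j+1},\nu_{j+1})\mapsto(s_j,\nu_j)$ in which we sample $s_j$ from the Gibbs kernel and then apply $L_j^{-1}$. We claim that the density proportional to $X(s\cdot\nu)^{-2N-2}$ on $\S^2\times\S^2$ is invariant.

Fix $\nu$ and let $g=e^{-\alpha[\nu]/2}$. Let $z,z'$ be unit vectors with directions $p,p'$, and let $w,w'$ be the directions of $gz$, $g^{-1}z'$. Since $\langle z,z'\rangle=\langle gz,g^{-1}z'\rangle$, \eqref{dir} gives
$$1+p\cdot p'=X(p\cdot\nu)X(-p'\cdot\nu)(1+w\cdot w').$$
The area elements satisfy $dw=X(p\cdot\nu)^{-2}dp$. Hence
$$\int_{\S^2}(1+p\cdot p')^{2N}X(p\cdot\nu)^{-2N-2}dp=C_N\,X(-p'\cdot\nu)^{2N}.$$
So $c_j'$ has law proportional to $X(-c')^{2N}dc'$. By \eqref{rec}, $X(-c')=X(c)^{-1}$ and $dc'=X(c)^{-2}dc$. Thus $c_j$ has law proportional to $X(c)^{-2N-2}dc$, and the claim follows by rotation invariance.

Take the corresponding two-sided stationary chain. Its first component has law $\mu_N$. The sequence $c_j$ is itself a Markov chain with a positive transition density, so it is ergodic. The variable $\log X(c_j)$ has density proportional to $e^{-(2N+1)y}$ on $[-\alpha,\alpha]$, so its mean is negative. By \eqref{rec} and the ergodic theorem, $\Psi_j$ decays exponentially. Since $\det L_j=1$, there is only one decaying direction. It is therefore a function of $(s_i)_{i\ge j}$.

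The density bound follows from
$$3\eta(1-c)\le(2N+2)\log\big(X(c)/X(1)\big)\le5\eta(1-c).$$
It implies
\beq\label{mom}
\E(1-c_j)\les(1+\eta)^{-1},\qquad\E(1-c_j)^2\les(1+\eta)^{-2}.
\eeq
Finally, by \eqref{rec},
$$c_j-\alpha(1-c_j^2)+O(\alpha^2)=c_j'=\tfrac N{N+1}c_{j+1}+m_j,$$
where $m_j=(s_j-\frac N{N+1}s_{j+1})\cdot\nu_{j+1}$. By \eqref{step} the $m_j$ are reversed martingale differences. They satisfy
$$|m_j|\les|A_{j+1}|(1-c_{j+1}^2)^{\q}+|A_{j+1}|^2+\e,$$
so $\E m_j^2\les\e(1+\eta)^{-1}$. We sum in $j$ and bound $c_0-c_{\Lambda N}$ by \eqref{mom}. This gives \eqref{lln}.
\end{proof}

The reflection $s_j\mapsto s_{-1-j}$ preserves \eqref{chain} and $\mu_N$. Together with $\Psi_j\mapsto\sigma_2\overline{\Psi_{-j}}$, it carries solutions of the Lax pair at $\l$ to solutions at $-\bar\l$. So every statement about the solution decaying at $+\infty$ has a counterpart at $-\infty$, with $\xi$ replaced by $-\xi$.

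In the rest of this section $\psi$ and $\phi$ denote the values at $j=0$ of the solutions for $s(0)$ which decay at $+\infty$ and at $-\infty$, normalized to length one.

\begin{l1}\label{same}
In the setting of Proposition \ref{cauchy}, for each fixed $\l$, both $\det(\psi,\tilde\psi)$ and $\det(\phi,\tilde\phi)$ tend to zero in probability.
\end{l1}

\begin{proof}
It suffices to treat $\psi$. Constants here may depend on $\l$. Fix $\Lambda$. For both sequences the product $L_{\Lambda N-1}\cdots L_0$ is an Euler scheme for \eqref{Lx}. It converges in probability to the matrix $M=M(\Lambda,0)$ of the limiting path. Moreover $|\det(\psi,\tilde\psi)|\le|M\psi||M\tilde\psi|$. By \eqref{rec} and \eqref{lln},
$$\log|L_{\Lambda N-1}\cdots L_0\psi|=-2\eta^2\e\sum_{0\le j<\Lambda N}(1-c_j^2)+Z,\qquad\E|Z|\les\Lambda^{\q}+\Lambda\e .$$
If $\e\sum(1-c_j^2)<\Lambda^{3/4}$, then at least half of the terms satisfy $1-c_j^2<2\Lambda^{-1/4}$. By the density bound and Markov's inequality, this has probability $O(\Lambda^{-1/4})$. So for large $N$ the left side is at most $-\eta^2\Lambda^{3/4}$, outside an event of probability $O(\Lambda^{-1/4})$. The same holds for $\tilde\psi$. Let $N,\tilde N\to\infty$ and then $\Lambda\to\infty$.
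\end{proof}

\subsection{Estimates along the flow}

Define $T_j$ by $\dot T_j=V_jT_j$, $T_j(0)=I$, and write $T=T_0(t)$. This matrix is admissible on $|\l|<N$, and $T'(0)=i[\Gamma(t,0)]$. Put
$$\omega=\xi(4\eta-1),\qquad\mathcal E=(1+|t|)\,r\,(1+\eta)^{-\q}.$$

\begin{l1}\label{cur}
For every Gibbs solution,
$$\E\big|\log|T\psi|+t\omega\big|+\E\big|\log|T\phi|-t\omega\big|+\E\big|\log|\det(\psi,\phi)|\big|\les\mathcal E .$$
\end{l1}

\begin{proof}
The direction of $\phi$ depends only on $(s_j)_{j<0}$. Given $(s_j)_{j\le0}$, the direction of $\psi$ has density $\les1+\eta$, by the Markov property and Lemma \ref{weyl}. By \eqref{dir}, $\E\log^2|\det(\psi,\phi)|\les1+\eta$. This handles the third term. By reflection it remains to treat the first.

The sequence $\Psi_j(t)=T_j(t)\Psi_j$ solves the recursion for $s(t)$. On a bounded time interval $\log|T_j|\le\int|V_j|dt'$. For fixed $N$ this integral has a second moment bounded uniformly in $j$, so it is almost surely $o(j)$ by Borel--Cantelli. Hence $\Psi_j(t)$ is the decaying solution for $s(t)$. Since $s(t)$ has law $\mu_N$, Lemma \ref{weyl} applies to it at each time.

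We have
$$\frac d{dt}\log|\Psi_j|=-\operatorname{Im}\frac{N\l}{1+\e^2\l^2}\,A_j\cdot\nu_j-\operatorname{Im}\frac{\l^2}{1+\e^2\l^2}\,\big(2c_j+(s_j\times A_j)\cdot\nu_j\big).$$
We average over $0\le j<N$. Both $A_j\cdot\nu_j$ and $(s_j\times A_j)\cdot\nu_j$ are reversed martingale differences bounded by $|A_j|(1-c_j^2)^{\q}$. By \eqref{step} and \eqref{mom}, they contribute $O(r(1+\eta)^{-\q})$ in $L^2$. The remaining term is
$$-4\xi\eta+\xi\,\e\sum_{0\le j<N}4\eta(1-c_j)+O(\e^2r^4).$$
Now
$$4\eta(1-c)-1=\big(2\eta(1-c^2)-c\big)+2\eta(1-c)^2-(1-c).$$
By \eqref{lln} with $\Lambda=1$ and by \eqref{mom}, the remaining term equals $-\omega$ up to $O(r(1+\eta)^{-\q})$ in $L^1$. Integrating in time,
$$\E\Big|\e\sum_{0\le j<N}\log\frac{|\Psi_j(t)|}{|\Psi_j(0)|}+t\omega\Big|\les\mathcal E .$$
To remove the average we use \eqref{rec} at times $0$ and $t$:
$$\log|\Psi_j|=\log|\Psi_0|-\frac{j\alpha}2+O\Big(\alpha\sum_{0\le i<N}(1-c_i)\Big),\qquad0\le j<N .$$
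The terms $j\alpha/2$ cancel between the two times, and the error is $O(1)$ in $L^1$ by \eqref{mom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cauchy}]
After shifting indices we may take $x=0$. Let $\Phi=(\psi,\phi)$ and $\Xi=T\Phi e^{t\omega\sigma_3}$. Then $\det\Xi=\det\Phi$, and $\E\log^+|\Xi|\les\mathcal E$ by Lemma \ref{cur}. We have
$$\tilde TT^{-1}=\tilde\Xi\,e^{-t\omega\sigma_3}\,\tilde\Phi^{-1}\Phi\,e^{t\omega\sigma_3}\,\Xi^{-1}.$$
The diagonal entries of $(\det\tilde\Phi)\tilde\Phi^{-1}\Phi$ are bounded by $1$. Its other entries are, up to sign, the determinants in Lemma \ref{same}. Therefore
$$\E\log|\tilde TT^{-1}|\le C\mathcal E+\E\log\Big(1+e^{2|t\omega|}\big(|\det(\psi,\tilde\psi)|+|\det(\phi,\tilde\phi)|\big)\Big).$$
For fixed $r$ the last term is bounded on the half-circle, and it tends to zero for each $\l$ by Lemma \ref{same}. By Lemma \ref{bern}, Fubini's theorem and the reverse Fatou lemma,
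$$\limsup\E|\Gamma(t,0)-\tilde\Gamma(t,0)|\les\Av_r\mathcal E\les(1+|t|)\,r^{-\q}.$$
Let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
a) We first prove tightness. Here $\|\cdot\|_p$ is the $L^p$ norm on the probability space, and $2\le p\le N$. By \eqref{step} and Burkholder's inequality, $\|s_i-s_j\|_p\les_p(\e|i-j|)^{\q}$. Let $\chi_j$ be a tent function of total mass one and half-width $m$ sites. Summing by parts in \eqref{chain} gives in the same way
$$\Big\|\frac d{dt}\sum_j\chi_js_j\Big\|_p\les_p(m\e)^{-3/2}.$$
We choose $m=\lceil N|t-t'|^{\q}\rceil$, noting that no averaging takes place when $m=1$. This gives
$$\|u^N(t,x)-u^N(t',x')\|_p\les_p|x-x'|^{\q}+|t-t'|^{\frac14}.$$
By Kolmogorov's criterion the $u^N$ are tight in $C(\R^2;\R^3)$.

For two sequences as in Proposition \ref{cauchy} the pairs are tight. By that proposition and \eqref{cons}, every limit law is carried by the diagonal. So their distance tends to zero in probability. In particular a single sequence is Cauchy in probability and has a limit $u$.

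Given two approximating sequences on different probability spaces, couple them so that they have the same $u_0$ and are conditionally independent given $u_0$. Their limits agree almost surely. For two copies of one sequence, this shows that the conditional law of $u$ given $u_0$ is a point mass. So $u$ is a Borel function of $u_0$. For two different sequences it shows that the function is the same.

b) Since $u^N(t)$ has law $\mu_N$, its limit has law $\mu$. The functions $u^N(t'+\cdot)$ are Gibbs solutions whose data converge to $S_{t'}u_0$. Applying a) to them gives the group law.

c) By \eqref{chain},
$$\e\sum_j\chi(\e j)(s_j(t)-s_j(0))=-\int_0^tJ\,dt',\qquad J=\sum_j\frac{\chi(\e j)-\chi(\e j-\e)}\e A_j .$$
Fix $\delta\in(\e,1)$, put $j_l=\lfloor Nl\delta\rfloor$, and let $J_\delta=\sum_l\chi'(l\delta)\,s_{j_l}\times s_{j_{l+1}}$. We claim that $\|J-J_\delta\|_2\les_\chi\delta^{\q}$ at each time.

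Freezing the coefficient of $A_j$ on each block costs $O(\delta)$, by orthogonality. The error left on the $l$-th block is $\chi'(l\delta)$ times
\begin{align*}
D_l&=s_{j_l}\times s_{j_{l+1}}-\sum A_{j+1}\\
&=\sum(s_{j_l}-s_j)\times(s_{j+1}-s_j)+\sum(s_j\times s_{j+1}-A_{j+1}),
\end{align*}
with sums over $j_l\le j<j_{l+1}$. In the first sum of the last line, split $s_{j+1}-s_j$ into a martingale difference and a drift $O(\e)$. The terms of the second sum are $O(|A_{j+1}|^3)$. Thus $\|D_l\|_2\les\delta$. Moreover $D_l$ has mean zero given $(s_i)_{i\le j_l}$, so the $D_l$ are orthogonal. There are $O(1/\delta)$ blocks, and the claim follows.

As $N\to\infty$, part a) shows that $J_\delta$ converges to
$$\sum_l\chi'(l\delta)\,u(t',l\delta)\times\big(u(t',l\delta+\delta)-u(t',l\delta)\big).$$
As $\delta\to0$ these sums converge in $L^2$ to the It\^o integral. The convergence is uniform in $t'$, because $u(t')$ has law $\mu$. This proves \eqref{ito}.
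\end{proof}

\section{Radial maps on the plane}\label{rad}

In the variable $y=|x|^2/4$ the area element is a multiple of $dy$, and \eqref{SM} becomes
$$u_t=(y\,u\times u_y)_y,\qquad y>0 .$$
By \cite{GK}, radial data in $H^2_Q(\R^2)$ have unique global solutions in $L^\infty_{loc}(\R;H^2_Q)$. We use Section \ref{lin} on the half-line and write
$$f_u(\l)=\psi(0;\l),\qquad G(y)=e^{i\l y}M(y,0)^{-1}.$$
Then $f_u=G(y)\psi(y)$ and $G_y=2i\l GP$. From $(GG^*)_y=-4\eta\,GPG^*$ we get $|G|\le1$ and $\|GP\|^2_{L^2}\les\eta^{-1}$. In particular $G(y)e_1\to f_u$ as $y\to\infty$.

Call a holomorph $f:\C_+\to\C^2$ with $|f|\le1$ {\it irreducible} if in every holomorphic factorization $f=g\tilde f$, with $g$ scalar and $|g|,|\tilde f|\le1$, the factor $g$ is a unimodular constant. This property is invariant under automorphisms of $\C_+$. By \eqref{ty2} it implies $\tau(f)=0$.

\begin{l1}\label{radial}
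a) For radial $H^2_Q$ solutions, $f_{u(t)}(\l)=f_{u_0}\big(\l/(1+2t\l)\big)$.

b) If $u\in L^2_Q$ is reduced, then $f_u$ is irreducible.

c) If $u\in L^2_Q$, then $(1-|f_u(\l)|^2)/\eta\to\|u-Q\|^2_{L^2(dy)}$ as $\l\to0$ nontangentially.
\end{l1}

\begin{proof}
a) Let $\l$ depend on time through $\dot\l=2\l^2$. The equation is then the compatibility condition for $\Psi_y=i\l[u]\Psi$, $\Psi_t=yV\Psi$, with $V$ as in \eqref{Lt}. Since $yV$ vanishes at $y=0$,
$$\frac{dG}{dt}=yG(2i\l^2-V)=yG\big(4i\l^2P-i\l[u\times u_y]\big).$$
We have $[u\times u_y]=P[u\times u_y]+[u\times u_y]P$ and $|Pe_1|=\q|u-Q|$. Hence
$$\Big|\frac{d}{dt}Ge_1\Big|\les_\l y\,\big(|GP||u_y|+|u_y||u-Q|+|GP||u-Q|\big).$$
The bracket is integrable over $y\ge1$ and bounded time intervals. So the time integral of the right side tends to zero along some sequence $y\to\infty$. Thus $f_{u(t)}(\l(t))$ is constant, which is the claim.

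b) Let $f_u=g\tilde f$. By Proposition \ref{red}, $\tau(f_u)=0$, so $\tau(g)=0$. The function $e^{2i\l y}\psi(y)/g=e^{i\l y}M(y,0)\tilde f$ is bounded by $1$ and has type at most $-2y$. By \eqref{ty2}, $|\psi(y)|\le|g|$. Letting $y\to\infty$ gives $|g|=1$.

c) By \eqref{en} the quotient equals $4\|P\psi\|_{L^2}^2$. If $u-Q$ has compact support, then $P\psi\to Pe_1$ in $L^2$. The general case follows from \eqref{lip}, since $|\l|/\eta$ stays bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Radial $H^2_Q$ maps are continuous, hence reduced, and they are dense in the radial part of $L^2_Q$. Let such data $u_0^k$ converge to a reduced $u_0$, let $t_k\to t$, and put $v^k=u^k(t_k)$. By Lemmas \ref{jost} and \ref{radial}, $f_{v^k}$ converges to the irreducible function
$$f(\l)=f_{u_0}\big(\l/(1+2t\l)\big).$$
By \eqref{bike}, the squared $L^2$ distance from $v^k$ to some $2\kappa$-Lipschitz map is at most $-2\kappa^{-1}\log|f_{v^k}(i\kappa)|$. Since $\tau(f)=0$, the sequence $v^k$ is precompact in $L^2(0,Y)$ for every $Y$.

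Let $v$ be a limit point, with transfer matrix $M$. It lies in $L^2_Q$ by Fatou's lemma. The limit $e^{-i\l y}M(y,0)f$ of the functions $\psi^k(y)$ solves the equation for $\psi$ with potential $v$, and is bounded by $1$. Any two bounded solutions are proportional, because their determinant is a multiple of $e^{-2i\l y}$. Thus $f=gf_v$ with $|g|\le1$, and by irreducibility $|f_v|=|f|$.

It follows that $v$ is reduced. By Lemma \ref{radial} c) and the conservation of mass,
$$\|v-Q\|_{L^2}=\|u_0-Q\|_{L^2}=\lim\|v^k-Q\|_{L^2}.$$
So the convergence to $v$ holds in $L^2_Q$.

Let $\tilde v$ be another limit point, with transfer matrix $\tilde M$. Complete $z=f/|f|$ to a matrix $(z,z')\in SU(2)$. Both $M=M(y,0)$ and $\tilde M=\tilde M(y,0)$ have norm at most $e^{\eta y}$, and both map $z$ to a vector of length at most $e^{-\eta y}/|f|$. Therefore
$$|\tilde MM^{-1}|=\big|\tilde Mz\,(Mz')^\flat-\tilde Mz'\,(Mz)^\flat\big|\le2/|f| .$$
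Lemma \ref{bern} gives $\int_0^y\tilde v=\int_0^yv$ for all $y$, so $\tilde v=v$. The limit thus depends only on $(u_0,t)$. Continuity and the group law follow as in the proof of Theorem \ref{T2}.
\end{proof}

\end{document}
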